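\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gH}{\mathfrak{H}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
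\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\title[Bogoliubov correction for square-integrable condensates]{Validity of the Bogoliubov correction for almost every square-integrable condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons in $\R^3$ with the repulsive interaction $N^{3\beta-1}w(N^\beta(x-y))$. The initial condensate has an arbitrary momentum distribution and random phases. In general it lies in no Sobolev space of positive order, whereas the limiting cubic equation is ill-posed below $H^{1/2}$. We prove that almost surely the Bogoliubov approximation holds in norm on a nontrivial time interval, for all $0\le\beta\le1$. If the randomization is fine, then with high probability it holds uniformly for all times. The excitations need not be quasi-free or have finite kinetic energy. For $\beta\ge1/2$ the coupling constant must be renormalized: without this, the squared error for product states is exactly of order $\min\{1,N^{2\beta-1}\}$ for $0<\beta\le1$.
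\end{abstract}

\maketitle

\section{Introduction}

We study the evolution $\Psi_N(t)=e^{-itH_N}\Psi_N(0)$ in $\gH^N=\bigotimes^N_{\rm sym}L^2(\R^3)$, where
$$
H_N=\sum_{j=1}^N-\Delta_{x_j}+\frac1{N-1}\sum_{j<k}w_N(x_j-x_k),\qquad w_N(x)=N^{3\beta}w(N^\beta x).
$$
Throughout, $0\le\beta\le1$, and $0\ne w\in C^1_c(\R^3)$ is non-negative, radial and non-increasing. Bogoliubov's theory predicts that the form
\begin{equation}\label{eq:ansatz}
\Psi_N(t)\approx\sum_{n=0}^N u(t)^{\otimes(N-n)}\otimes_s\psi_n(t)
\end{equation}
is preserved in norm, with a nonlinear Schr\"odinger equation for the condensate $u(t)$ and a quadratic Hamiltonian for the excitations $(\psi_n(t))_n$.

This was proved in \cite{LNS} for $\beta=0$, and by Nam and Napi\'orkowski for $\beta<1/3$ \cite{NN1} and $\beta<1/2$ \cite{NN2}. The last paper is our starting point. It takes $u(0)\in W^{l,1}$ with $l$ large, and quasi-free excitations with controlled kinetic energy. The squared error is bounded there by $C_\eps(1+t)^{1+\eps}N^{(2\beta-1+\eps)/2}$, and the range of $\beta$ is conjectured to be optimal. For coherent states see \cite{GV,GMM,GM,Kuz,BCS}. With short-range correlations built into the initial state, norm approximations were later obtained for $\beta<1$ and $u(0)\in H^4$ \cite{BNNS}, and for $\beta=1$ and $u(0)\in H^6$ \cite{COS}. For $\beta=0$ and smooth data, a bound that is uniform in time is proved in \cite{NRS}.

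For $\beta>0$ all these results need a smooth condensate. The derivations of the leading order in \cite{ESY1,ESY2,CH} need finite energy. Some restriction is unavoidable, because the cubic equation on $\R^3$ is ill-posed in $H^s$ for $s<1/2$ \cite{CCT}.

In this paper we go below that threshold, to the largest space in which \eqref{eq:ansatz} makes sense. We take any function in $L^2(\R^3)$ and randomize the phases of its Fourier transform on a grid of cubes. We show that \eqref{eq:ansatz} then holds almost surely, up to and including the Gross--Pitaevskii scaling $\beta=1$. For $\beta>0$ we know of no earlier result for data of supercritical regularity, even for density matrices. For the data of \cite{NN2} we obtain the optimal power of $N$, uniformly in time, and we prove that the ansatz of that paper fails for $\beta\ge1/2$.

The randomization is that of \cite{LM,BOP}. Almost sure local solvability of the limiting equation for rough data can be obtained from the dispersive estimate \cite{PW}, but this does not control the number of pairs created from the condensate. Moreover, by Galilean invariance the nonlinear part of $u$ need not be smoother than the data. We show instead that it is smoother in a Galilean invariant sense. On the many-body side no energy estimate is available. We replace it by a Strichartz estimate for $n$ interacting particles whose constant is polynomial in $n$.

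\section{Main result}\label{sec:main}

Let $g$ be an even non-negative measure on $\R^3$ of mass at most $\int w$. The condensate solves the Hartree equation
\begin{equation}\label{eq:Hartree}
i\partial_tu=(-\Delta+g*|u|^2)u,\qquad\|u(0)\|_2=1,
\end{equation}
on an interval $I=[0,t_*)$, $t_*\le\infty$, in the class $C(I;L^2)\cap L^4(I;L^6)$.

Let $\cF$ be the bosonic Fock space over $\gH=L^2(\R^3)$, with the usual operators $a_x$, $a_x^*$, $\dG(\cdot)$ and $\cN$. For $s\in\R$ let $\cF_s$ be the space with norm $\|\Phi\|_{(s)}=\|(1+\cN)^s\Phi\|$. Put $Q(t)=1-|u(t)\rangle\langle u(t)|$, and let $\cF_+(t)$ be the Fock space over $\gH_+(t)=Q(t)\gH$. The excitation vector $\Phi(t)=(\psi_n(t))_n\in\cF_+(t)$ has norm one and solves the Bogoliubov equation
\begin{equation}\label{eq:Bog}
i\partial_t\Phi=\big(\dG(h)+\cP(K)\big)\Phi,\qquad
\cP(K)=\frac12\iint\big(K(x,y)a_x^*a_y^*+\text{h.c.}\big)\dd x\dd y.
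\end{equation}
Here $h=-\Delta+g*|u|^2+QK_1Q$, the operator $K_1$ has kernel $u(x)g(x-y)\overline{u(y)}$, and $K=K^g$, where
$$
K^\sigma=Q\otimes Q\,\big[u(x)\sigma(x-y)u(y)\big].
$$

If $g$ is a multiple of the Dirac mass $\delta$, then \eqref{eq:Bog} contains an infinite phase. In that case we set $\Phi(t)=\cU(t)\Phi(0)$, where $\cU(t)$ is a unitary operator such that
\begin{equation}\label{eq:Weyl}
\cU(t)e^{a^*(\varphi(0))-a(\varphi(0))}\cU(t)^*=e^{a^*(\varphi(t))-a(\varphi(t))}
\quad\text{whenever}\quad i\partial_t\varphi=h\varphi+K\overline\varphi .
\end{equation}
This determines $\cU(t)$ up to a phase. Its existence is part of our results.

We always take $\Psi_N(0)=\sum_{n\le N}u(0)^{\otimes(N-n)}\otimes_s\psi_n(0)$, where $u^{\otimes j}\otimes_s\psi=(j!)^{-1/2}a^*(u)^j\psi$. The error is
$$
D_N=\sup_{t\in I}\,\inf_{\theta\in\R}\Big\|\Psi_N(t)-e^{i\theta}\sum_{n=0}^Nu(t)^{\otimes(N-n)}\otimes_s\psi_n(t)\Big\|.
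$$

Let $V=w_N/(N-1)$, and let $f$ solve $(-2\Delta+V)f=0$ with $f\to1$ at infinity. The renormalized coupling is
$$
c_N=\frac{\int w_Nf}{\int w},\qquad C^{-1}N^{\beta-1}\le1-c_N\le CN^{\beta-1}.
$$
For $\beta=1$ we have $\int w_Nf=8\pi\ga+O(N^{-1})$, where $\ga$ is the scattering length of $w$.

Finally, fix a normalized $\phi\in L^2(\R^3)$ and a grid of cubes $q$ of side $\lambda>0$ in momentum space. Let $P_q$ be the projection onto momenta in $q$. We put
\begin{equation}\label{eq:random}
u(0)=\sum_qe^{i\theta_q}P_q\phi,
\end{equation}
with independent $\theta_q$, uniformly distributed in $[0,2\pi)$. Since $|\widehat{u(0)}|=|\widehat\phi|$, no Sobolev regularity is gained.

\begin{theorem}[Bogoliubov dynamics for almost every condensate]\label{thm:main}
There are a universal exponent $p_*$, a constant $C_w$ depending only on $w$, and a random time $t_*\in(0,\infty]$ with
$$
{\rm Prob}(t_*=\infty)\ge1-C_w\lambda ,
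$$
such that almost surely \eqref{eq:Hartree}, \eqref{eq:random} has a unique solution on $I=[0,t_*)$ for every $g$, and the following holds.
\begin{itemize}
\item[(i)] If $0\le\beta<1/2$ and $g=w_N$, then $D_N^2\le CN^{2\beta-1}\|\Phi(0)\|_{(p_*)}^2$.
\item[(ii)] If $0\le\beta<1$ and $g=c_Nw_N$, then $D_N^2\le CN^{\beta-1}\|\Phi(0)\|_{(p_*)}^2$.
\item[(iii)] If $\beta=1$ and $g=8\pi\ga\,\delta$, then $D_N\to0$ for every fixed $\Phi(0)\in\cF_+(0)$.
\item[(iv)] If $0<\beta\le1$, $g=w_N$ and $\Psi_N(0)=u(0)^{\otimes N}$, then $D_N^2\ge C^{-1}\min\{1,N^{2\beta-1}\}$ for large $N$.
\end{itemize}
The random constant $C$ is independent of $N$ and $\Phi(0)$.
\end{theorem}

The upper bounds follow from a deterministic statement. Define
\begin{gather*}
\cB(u)^2=\big\||i\partial_t+\tfrac12\Delta|^{1/4}(\one_Iu^2)\big\|_{L^2(\R^4)}^2+\int_{\R^3}\frac{\varpi(y)^2}{|y|^4}\dd y,\\
\varpi(y)^2=\|u(\cdot+y)u(\cdot-y)-u^2\|^2_{L^2(I\times\R^3)}+\big\||u(\cdot+y)|^2-|u|^2\big\|^2_{L^2(I\times\R^3)}.
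\end{gather*}
Each term measures half a derivative in the \emph{relative} momentum of two particles. Thus $\cB$ is Galilean invariant and bounds no Sobolev norm of positive order.

\begin{theorem}[Deterministic criterion]\label{thm:det}
Let $u$ solve \eqref{eq:Hartree} on $I$, and assume
\begin{equation}\label{eq:H}
\|u\|_{L^4(I;L^6)}+\cB(u)\le\kappa_0 .
\end{equation}
\begin{itemize}
\item[(A)] Let $g=cw_N$ with $c\in[0,1]$. Here $c$, $u(0)$ and $\Phi(0)$ may depend on $N$. Then
$$
D_N\le C\eps\,\|\Phi(0)\|_{(p_*)},\qquad\eps=N^{(\beta-1)/2}+N^{1/2}|c-c_N|,
$$
where $C$ depends only on $w$ and $\kappa_0$. If $c=1$, the phase in $D_N$ can be taken to be $\frac N2\int_0^t\langle|u|^2,w_N*|u|^2\rangle$.
\item[(B)] Let $\beta=1$ and $g=8\pi\ga\,\delta$, with $u(0)$ and $\Phi(0)$ fixed. Then $D_N\to0$.
\end{itemize}
\end{theorem}

Condition \eqref{eq:H} holds on $I=[0,\infty)$ for all data bounded in $H^1$ (Lemma \ref{lem:Hartree}). The phase in (A) is the one produced by the constant $\mu_N(t)$ in the equations of \cite{NN2}. For quasi-free states, all moments of $\cN$ are bounded by powers of the first \cite[Lemma 5]{NN1}. Hence, under the hypotheses of \cite[Theorem 1]{NN2}, the squared error is $O(N^{2\beta-1+\eps'})$ for every $\eps'>0$, uniformly in time. Statement (iv) also holds, with the same proof, for every fixed $u(0)\in H^1$.

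Theorem \ref{thm:main} and \eqref{eq:Lip} below imply that for $0<\beta\le1$ the one-body density matrix of $e^{-itH_N}u(0)^{\otimes N}$ converges almost surely in trace norm, uniformly on $I$. The limit is the projection onto the solution of the cubic equation, with coupling $\int w$ if $\beta<1$ and $8\pi\ga$ if $\beta=1$. We obtain no rate at $\beta=1$, and we do not know whether one can take $t_*=\infty$ almost surely.

Section \ref{sec:eff} treats the effective equations, and Section \ref{sec:nbody} the interacting Strichartz estimate. In Section \ref{sec:Bog} we rewrite the many-body equation and prove the main a priori bound. The theorems are proved in Section \ref{sec:proof}.

\section{Well-posedness of the effective equations}\label{sec:eff}

\subsection{Free estimates}
Let $\psi\in L^2(\R^{3n})$, and let $z$ be one of the coordinates $x_j$ or $x_{ij}=x_i-x_j$. Put
$$
\|\psi\|_{6,z}=\sup\{\|A(z)\psi\|:\|A\|_3\le1\},\qquad[\psi]=\max_z\|\psi\|_{6,z},
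$$
and $[\psi]=0$ if $n=0$. The first norm is $L^6$ in $z$ and $L^2$ in the other variables. On a time interval we use
$$
\|\psi\|_{\cX}=\sup_t\|\psi(t)\|+\|[\psi]\|_{L^2_t},\qquad
\|F\|_{\cX'}=\sup_{\|\eta\|_\cX\le1}\Big|\int\langle\eta,F\rangle\dd t\Big|.
$$
Estimates of the next type go back to \cite{IO}; see also \cite{Hong,CGMZ}.

\begin{lemma}\label{lem:free}
Let $n\ge1$. If $i\partial_t\psi=-\Delta\psi+F$ on an interval starting at $t_0$, then
$$
\|\psi\|_\cX\le Cn^2\big(\|\psi(t_0)\|+\|F\|_{\cX'}\big).
$$
For $n=2$ one may replace $\|F\|_{\cX'}$ by $\||x_{12}|F\|_{L^2_{t,x}}$.
\end{lemma}

\begin{proof}
By duality it suffices to prove, uniformly in $z,z'$ and $n$, the homogeneous endpoint estimate and the retarded estimate from $L^2_tL^{6/5}_{z'}L^2$ to $L^2_tL^6_zL^2$.

Suppose that $z$ and $z'$ are not orthogonal. Then $e^{-it\Delta}ze^{it\Delta}$ and $z'$ form a canonical pair with commutator of size $|t|$, so
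\begin{equation}\label{eq:disp}
\|A(z)e^{it\Delta}B(z')\|\le C|t|^{-3/2}\|A\|_2\|B\|_2 .
\end{equation}
Apply \cite[Theorem 10.1]{KT} to the direct sum of two copies of the flow, written in the coordinates $z$ and $z'$. This gives both estimates, even with the Lorentz space $L^{6/5,2}\supset|z|^{-1}L^2$.

If $z$ and $z'$ are orthogonal, then $A$ and $B$ act on different tensor factors, and
\begin{equation}\label{eq:orth}
|\langle\eta(t),Ae^{i(t-s)\Delta}B\eta'(s)\rangle|\le\|Be^{i(s-t)\Delta}\eta(t)\|\,\|Ae^{i(t-s)\Delta}\eta'(s)\|.
\end{equation}
Here $A$ may depend on $t$ and $B$ on $s$. The Cauchy--Schwarz inequality in $(s,t)$ and the homogeneous estimate finish the proof.
\end{proof}

Suppose that $W(t)$ is real-linear and that
\begin{equation}\label{eq:W}
\|W\varphi\|_2\le m\|\varphi\|_6+m^2\|\varphi\|_2,\qquad m\in L^2(I).
\end{equation}
Divide $I$ into intervals on which $\|m\|_{L^2}$ is small. Then Lemma \ref{lem:free} gives
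\begin{equation}\label{eq:lin}
\|\varphi\|_\cX\le C(\|m\|_{L^2})\big(\|\varphi(0)\|+\|F\|_{\cX'}\big)\quad\text{if}\quad i\partial_t\varphi=(-\Delta+W)\varphi+F.
\end{equation}
Hence solutions of \eqref{eq:Hartree} that are bounded in $L^4L^6$ are bounded in $L^2L^6$ and in $L^4_{t,x}$. Two such solutions with the same datum and with potentials $g,g'$ satisfy
\begin{equation}\label{eq:Lip}
\|u-u'\|_\cX\le C\big\|((g-g')*|u'|^2)u'\big\|_{L^1L^2}.
\end{equation}
From now on $W=h+\Delta$. It satisfies \eqref{eq:W} with $m=C(\|u\|_6+\|u\|_6^2)$, also on functions with values in a Hilbert space. So \eqref{eq:lin} holds for such functions, and for $n=2$ with $W_x+W_y$. The unitary propagator of $h$ maps $u(0)$ to $u(t)$.

\subsection{The Hartree equation}

\begin{lemma}\label{lem:Hartree}
{\rm(a)} For the datum \eqref{eq:random} there are $t_*$ as in Theorem \ref{thm:main} and an almost surely finite $\kappa_0$ such that, for every $g$, the solution exists on $[0,t_*)$ and satisfies \eqref{eq:H}.

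{\rm(b)} If $u(0)\in H^1$ and $g$ is a multiple of $w_N$ or of $\delta$, then \eqref{eq:H} holds on $[0,\infty)$, with $\kappa_0$ depending only on $w$ and $\|u(0)\|_{H^1}$.
\end{lemma}

We use the spaces $U^r$ and $V^2$ adapted to $e^{it\Delta}$. The atoms of $U^r$ are the functions $\sum_j\one_{J_j}(t)e^{it\Delta}\varphi_j$ with disjoint intervals $J_j$ and $\sum_j\|\varphi_j\|^r=1$. We need two facts from \cite[Section 2]{HHK}. First, for $F\in L^1L^2$ the $U^2$ norm of $\int_0^te^{i(t-s)\Delta}F\dd s$ is at most $C\sup|\int\langle\psi,F\rangle\dd t|$, taken over $\|\psi\|_{V^2}\le1$. Second, a linear map of norm at most $1$ on $U^4$ and at most $\tau\le1$ on $U^2$ has norm at most $C\tau(1+|\log\tau|)$ on $V^2$.

We also use the bilinear Strichartz estimate \cite{Bou}, \cite[Theorem 4.18]{KV}. If $v$ has momenta in a cube of side $d$, and $v'$ has momenta at distance at least $D\ge0$ from this cube, then
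\begin{equation}\label{eq:bil}
\|vv'\|_{L^2_{t,x}}\le Cd\,(d+D)^{-1/2}\|v\|_{U^2}\|v'\|_{U^2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:Hartree}]
In (a) we rescale, so that the grid consists of unit cubes and $g$ has mass at most $C\lambda$. Let $\cD_d$ be the family of dyadic cubes of side $d=1,2,4,\dots$. A \emph{block} is a function $v\in U^2$ with momenta in one cube of $\cD_d$, and its \emph{size} is $d^{3/4}\|v\|_{U^2}$. Let $\cA$ be the Banach space of sums of blocks, normed by the infimum of the sum of the sizes. By the Bernstein and Strichartz inequalities, $\cA\subset L^3L^6\cap L^4L^6$. We look for $u\in v_0+\cA$, where $v_0=e^{it\Delta}u(0)$.

\medskip\noindent{\bf Step 1: probabilistic bounds.}
For $q\in\cD_d$ with center $\xi_q$ put
\begin{gather*}
S_q=\Big(\sum_{q'\in\cD_1,\,q'\subset q}|P_{q'}v_0|^2\Big)^{1/2},\qquad Z_q=S_q\big(|P_qv_0|/S_q\big)^{14},\\
\alpha_q=\|P_q\phi\|+\|Z_q\|_{L^3L^6\cap L^4L^6},\qquad
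b_q=\max_{j=1,2,3}\|(P_qv_0)(t,x+2t\xi_q)\|_{L^2_{x_j}L^\infty_{t,x'}}.
\end{gather*}
Here $t\in\R$, and $x'$ denotes the two other components of $x$. The function $S_q$ is deterministic. By Khintchine's inequality, $(\E Z_q^6)^{1/6}\le CS_q$ pointwise. Minkowski's inequality then gives $\E\alpha_q^2\le C\|P_q\phi\|^2$.

For $b_q$ we use a unit-scale maximal estimate, as in \cite{DLM}. By Galilean invariance let $\xi_q=0$. The free flow, smoothly localized to a unit cube $q'\subset q$, has a kernel bounded by
$$
C\langle t\rangle^{-3/2}\big\langle(x-2t\xi_{q'})/\langle t\rangle\big\rangle^{-10}.
$$
Its $L^{12}_{t,x'}$ norm is at most $C\langle x_j/d\rangle^{-5/4}$. A $TT^*$ argument gives $\|P_{q'}v_0\|_{L^2_{x_j}L^{24}_{t,x'}}\le Cd^{1/2}\|P_{q'}\phi\|$. For $P_qv_0$, Bernstein's inequality in $(t,x')$ from $L^{24}$ to $L^\infty$ costs $d^{4/24}$. So Khintchine's inequality gives $\E b_q^2\le Cd^{4/3}\|P_q\phi\|^2$. Therefore
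$$
\Lambda^2:=\|v_0\|^2_{L^3L^6\cap L^4L^6}+\sum_d\sum_{q\in\cD_d}\big(d^{-1/50}\alpha_q^2+d^{-3/2}b_q^2\big)
\quad\text{satisfies}\quad\E\Lambda^2\le C.
$$

\medskip\noindent{\bf Step 2: nonlinear smoothing.}
Let each of $u_1,u_2,u_3$ be either $v_0$ or a block, and let $\Lambda_i$ be $\Lambda$ or the size of the block, respectively. We claim that on $I$,
\begin{equation}\label{eq:tri}
\Big\|\int_0^te^{i(t-s)\Delta}\big(g*(u_1\overline{u_2})\big)u_3\dd s\Big\|_\cA\le C\lambda\min\{1,t_*\}^{1/56}\Lambda_1\Lambda_2\Lambda_3 .
\end{equation}
If $u_i=v_0$, let $S^i_q,Z^i_q,\alpha^i_q$ be as in Step 1. If $u_i$ is a block, let $S_q^i=Z_q^i=|P_qu_i|$, and let $\alpha_q^i$ be the size of $P_qu_i$, regarded as a block on the smaller of the two cubes. In both cases
\begin{equation}\label{eq:dom}
|P_qu_i|=(S^i_q)^{13/14}(Z^i_q)^{1/14},\qquad\sum_{q\in\cD_D}(\alpha_q^i)^2\le CD^{1/50}\Lambda_i^2 .
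\end{equation}

Call a triple $(q_1,q_2,q_3)$ in $\cD_D$ \emph{close} if both $q_1$ and $q_3$ are within distance $3D$ of $q_2$. Decompose the momenta of $(u_1,u_2,u_3)$ into the close triples with $D=1$ and the triples, at all scales $D$, that are not close but have close parents. Each cube occurs in boundedly many of these triples.

Consider a triple of the second kind with ${\rm dist}(q_1,q_2)>3D$. A test function $\psi$ may be restricted to momenta in $q_1-q_2+q_3$. This set is covered by boundedly many cubes of $\cD_D$ and has distance at least $D$ from $q_3$. Write $S^i=S^i_{q_i}$, and similarly $Z^i,\alpha^i$. By \eqref{eq:bil} and the Bernstein and Minkowski inequalities,
$$
\|S^1S^2\|_{L^2L^{24/11}}\le CD^{-1/2}\alpha^1\alpha^2 ,
$$
because $d\,(d')^{1/8}\le(dd')^{3/4}$ for sides $d\le d'$. By H\"older's inequality and \eqref{eq:bil},
$$
\|S^3\psi\|_{L^2L^{24/13}}\le\|S^3\psi\|_{L^2L^2}^{3/4}\big(\|S^3\|_{L^4L^3}\|\psi\|_{L^4L^3}\big)^{1/4}\le CD^{-3/8}\alpha^3\|\psi\|_{U^2}.
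$$
Thus $\psi\mapsto S^1S^2S^3\psi\in L^1_{t,x}$ has norm at most $CD^{-7/8}\alpha^1\alpha^2\alpha^3$ on $U^2$. Placing each $S^i$ in $L^3L^6$, we see that its norm on $U^4$ is at most $C\alpha^1\alpha^2\alpha^3$. So passing to $V^2$ costs a factor $C\log2D$. Moreover,
$$
\|Z^1Z^2Z^3\psi\|_{L^1(I\times\R^3)}\le C\min\{1,t_*\}^{1/4}\alpha^1\alpha^2\alpha^3\|\psi\|_{V^2}.
$$
By \eqref{eq:dom} and H\"older's inequality,
$$
\Big\|\psi\prod_{i=1}^3P_{q_i}u_i\Big\|_{L^1(I\times\R^3)}\le CD^{-4/5}\min\{1,t_*\}^{1/56}\alpha^1\alpha^2\alpha^3\|\psi\|_{V^2}.
$$
This bound is unchanged if the factors are translated separately in space, so we may integrate against $g$. If ${\rm dist}(q_3,q_2)>3D$ instead, exchange the indices $1$ and $3$. For $D=1$ the $L^3L^6$ bounds suffice. Summing over the triples gives \eqref{eq:tri}, since $\frac34-\frac45+\frac3{100}<0$.

The contraction principle now gives a solution with $\|u-v_0\|_\cA\le\Lambda$, provided that $C\lambda\min\{1,t_*\}^{1/56}\Lambda^2\le1$. By Markov's inequality, $t_*=\infty$ is allowed with probability at least $1-C_w\lambda$. Uniqueness follows from \eqref{eq:Lip}.

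\medskip\noindent{\bf Step 3: the bound on $\cB$.}
Define $\cB(v,v')$ like $\cB(u)$, with $u^2$, $u(\cdot+y)u(\cdot-y)$, $|u|^2$ replaced by $vv'$, $v(\cdot+y)v'(\cdot-y)$, $v\overline{v'}$. Its first term is the $\dot H^{1/4}(\R;L^2)$ norm of $e^{-it\Delta/2}\one_Ivv'$. For disjoint intervals $J_j$, the fractional Hardy inequality gives
$$
\Big\|\sum_j\one_{J_j}F_j\Big\|_{\dot H^{1/4}}^2\le C\sum_j\|F_j\|^2_{\dot H^{1/4}}.
$$
Hence bounds for free waves with $I=\R$ extend to $U^2$ and to every $I$.

Let $v,v'$ be free waves with momenta in $q,q'\in\cD_d$, and put $D=d+{\rm dist}(q,q')$. Then
\begin{equation}\label{eq:Bfree}
\cB(v,v')\le CD^{1/2}\sup_y\|v\,v'(\cdot+y)\|_{L^2_{t,x}} .
\end{equation}
Indeed, on $vv'$ the symbol of $i\partial_t+\frac12\Delta$ is $\frac12|\xi-\xi'|^2\le CD^2$. The two differences, as functions of $y$, have frequencies at most $CD$, so Bernstein's inequality gives a factor $\min\{1,D|y|\}$. For fixed $q'$, the contributions of different $q$ are almost orthogonal in $x$.

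For two blocks of sides $d\le d'$, split the second into cubes of side $d$. Then \eqref{eq:Bfree} and \eqref{eq:bil} give $\cB(v,v')\le Cd\|v\|_{U^2}\|v'\|_{U^2}$. So $\cB$ is bounded on $\cA\times\cA$.

Next let $v'$ be a free wave with momenta in $q'\in\cD_d$. If $D\le20d$, we bound $\|P_qv_0\,v'\|_{L^2}$ by $\|P_qv_0\|_{L^4L^6}\|v'\|_{L^4L^3}\le C\alpha_q\|v'(0)\|$. Otherwise $|(\xi-\xi_q)_j|\ge D/4$ on $q'$ for some $j$, and Plancherel's theorem gives
$$
\|v'(t,x+2t\xi_q)\|_{L^\infty_{x_j}L^2_{t,x'}}\le CD^{-1/2}\|v'(0)\|.
$$
The same bounds hold for translates of $v'$. Therefore
$$
\cB(v_0,v')^2\le C\sum_{q\in\cD_d}(d\alpha_q^2+b_q^2)\|v'(0)\|^2\le C\Lambda^2d^{3/2}\|v'(0)\|^2,
$$
and so $\cB(v,v_0)=\cB(v_0,v)\le C\Lambda\|v\|_\cA$. Finally, by independence of the phases,
$$
\E\,\cB(v_0,v_0)^2\le C\sum_{q,q'\in\cD_1}\cB(P_qv_0,P_{q'}v_0)^2+C\Big(\sum_{q\in\cD_1}\cB(P_qv_0,P_qv_0)\Big)^2\le C
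$$
for $I=\R$. This proves (a).

\medskip\noindent{\bf Step 4: finite energy.}
In (b), conservation of energy bounds $u$ in $L^\infty H^1$. The interaction Morawetz inequality $\|u\|_{L^4_{t,x}}^4\le C\sup_t\|u\|_2^3\|\nabla u\|_2$ holds for these $g$; see \cite{CKSTT} and \cite[Section 3]{GM}. Hence $u$ is bounded in $L^8L^4$. The nonlinearity $F$ satisfies
$$
\|F\|_{L^{8/5}L^{4/3}}\le C\|u\|^2_{L^8L^4}\|u\|_{L^{8/3}L^4}.
$$
So the Strichartz estimates bound $u$ in $L^2L^6$, and thus in $L^4L^6$. By \eqref{eq:lin} for $\nabla u$, the function $F$ is bounded in $L^1H^1$. The part of $u$ with momenta of order $d$ therefore has $U^2$ norm at most $C/d$. Thus $u$ is bounded in $\cA$, and Step 3 applies.
\end{proof}

\subsection{The pair kernel}
In the rest of this section and in Section \ref{sec:Bog} we assume \eqref{eq:H} and are in case (A) or (B) of Theorem \ref{thm:det}. Constants depend only on $w$, $\kappa_0$ and the weight indices. In case (B), $\eps$ denotes a sequence with $N^{-1/2}\le\eps\to0$, chosen so that Lemma \ref{lem:pair} holds.

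Let $w$ be supported in $|x|\le R$, and put
$$
\ell=N^{-\beta},\quad\gamma=\frac{N^\beta}{N-1},\quad\omega=1-f,\quad\wt g=w_Nf,\quad G_0=\frac1{8\pi|x|},\quad G=(N-1)\omega=G_0*\wt g .
$$
Then $V=\gamma\ell^{-2}w(\cdot/\ell)$, $\|V\|_{3/2}\le C\gamma$ and $0\le\omega\le\min\{1,C\gamma\}$. As in \cite{GM}, pairs are described by the linear equation
\begin{equation}\label{eq:k}
i\partial_tk^\sigma=(h_x+h_y)k^\sigma+K^\sigma,\qquad k^\sigma(0)=0 .
\end{equation}
We write $k=k^g$, $\wt k=k^{\wt g}$ and $\wt K=K^{\wt g}$. The functions $u$ and $h$ are always those defined by $g$. Let $k_x=k(x,\cdot)$, and
$$
\tn k=\sup_t\|k\|+\big\|\|k\|_{6,x}\big\|_{L^2_t}.
$$

\begin{lemma}\label{lem:pair}
The kernels $k(t)$ and $\wt k(t)$ belong to $\gH_+(t)^2$, and
$$
\tn k+\tn{\wt k}\le C,\qquad\tn{\wt k-k}+\|e_1\|_{L^2(I)}+\|e_2\|_{L^1(I)}\le C\eps .
$$
Here $e_2=\|\wt K\overline{\wt k}-K\overline k\|_{\rm HS}$ and
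$$
e_1^2=\big\|V*(|u|^2+\|\wt k_\cdot\|^2)\big\|_\infty+\iint V(x-y)|\wt k+G\,u\otimes u|^2+N\big\|(\wt g-g)*|u|^2\big\|_2^2 .
$$
\end{lemma}

\begin{proof}
Let $z=x-y$, $X=(x+y)/2$ and $\pi_z=\one_Iu(X+z/2)u(X-z/2)$. With $\partial=i\partial_t+\frac12\Delta_X$ we have $i\partial_t+\Delta_x+\Delta_y=\partial+2\Delta_z$.

We first solve $(\partial+2\Delta_z)k_0=\delta(z)\pi_0$ with $k_0(0)=0$. The function
$$
\kappa=-G_0(z)e^{-|z|\sqrt{|\partial|/2}}\pi_0\quad\text{satisfies}\quad(\partial+2\Delta_z)\kappa=\delta(z)\pi_0+(\partial+|\partial|)\kappa .
$$
By Plancherel's theorem in $(t,X)$,
$$
\big\||z||\partial|\kappa\big\|_{L^2}+\|\nabla_z(\kappa+G_0\pi_0)\|_{L^2}\le C\||\partial|^{1/4}\pi_0\|_{L^2}\le C.
$$
Let $\mu(\tau)$ be the $L^2_X$ norm of the Fourier transform in time of $e^{-it\Delta_X/2}\pi_0$. At relative momentum $\xi$, the $L^2_X$ norm of $\kappa(t)$ is at most $C\int\mu(\tau)(|\tau|+2\xi^2)^{-1}\dd\tau$, for all $t$. This majorant has norm at most $C\||\tau|^{1/4}\mu\|_2$ in $L^2(\dd\xi)$, because the kernel $(E/\tau)^{1/4}(E+\tau)^{-1}$ is bounded on $L^2(\R_+)$.

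Lemma \ref{lem:free} now bounds $k_0-\kappa$ in $\cX$. Sobolev's inequality in $z$ gives $[\psi]\le C\|\nabla_z\psi\|$. The Hardy--Littlewood--Sobolev inequality gives $\|G_0\pi_0\|_{6,x}\le C\|u\|_6^2$. Hence
$$
\tn{k_0}+\|[r_0]\|_{L^2_t}\le C,\qquad r_0:=k_0+G_0\pi_0 .
$$
Translations in $z$ act continuously on $k_0$ and $r_0$ in these norms. For the supremum in $t$ this follows from the majorant for $\kappa$, and from the Lorentz space estimate for $k_0-\kappa$.

Now let $\sigma=b\delta+\sigma'$, with $\sigma'$ even, bounded and supported in $|z|\le R\ell$. Put $|\sigma|_*=|b|+\ell^3\|\sigma'\|_\infty$. Write $k^\sigma=\sigma*_zk_0+r^\sigma$. Then $r^\sigma$ solves \eqref{eq:k} with the source
$$
\sigma'(z)(\pi_z-\pi_0)+(W_x+W_y)(\sigma*_zk_0)-u\otimes F^\sigma-F^\sigma\otimes u+\langle u,F^\sigma\rangle u\otimes u,
$$
where $F^\sigma=(\sigma*|u|^2)u$. Put $\rho_N^2=\int_{|y|\le R\ell}\varpi(y)^2|y|^{-4}\dd y\le\kappa_0^2$. Then
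\begin{equation}\label{eq:osc}
\int_{|z|\le R\ell}\|\pi_z-\pi_0\|_{L^2_{t,X}}^2\dd z\le C\ell^4\rho_N^2,\qquad
\|\sigma*|u|^2\|_{L^2_{t,x}}\le C\Big|\int\sigma\Big|+C|\sigma|_*\ell^{1/2}\rho_N .
\end{equation}
So the first term of the source has $\cX'$ norm at most $C|\sigma|_*\rho_N$. The others have $L^1L^2$ norm at most $C|\sigma|_*$. By \eqref{eq:lin},
$$
\|r^\sigma\|_\cX+\tn{k^\sigma}\le C|\sigma|_* .
$$
For bounded $\sigma$, Duhamel's formula shows that $k^\sigma\in\gH_+^2$. We also have
\begin{gather}
\wt k+G\,u\otimes u=\wt g*_zr_0+r^{\wt g}+G(z)(\pi_z-\pi_0),\label{eq:kG}\\
\|K^\sigma\overline{k'}\|_{\rm HS}\le\|u\|_6\|\sigma*_x(u\overline{k'})\|_{L^3_xL^2_y}\le C|\sigma|_*\|u\|_6^2\|k'\|_{6,x}\qquad(k'\in\gH_+^2).\label{eq:Kk}
\end{gather}
The last term of \eqref{eq:kG} contributes at most $C\gamma\rho_N^2$ to $\int e_1^2$, because $VG^2\le C\gamma\ell^{-4}$.

In case (A), $\sigma=\wt g-g$ satisfies $|\sigma|_*\le C(\gamma+|c-c_N|)$ and $|\int\sigma|\le C|c-c_N|$. All the claims follow, since $\|V\|_{3/2}\le C\eps^2$ and $N^{1/2}\gamma\ell^{1/2}\le C\eps$.

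In case (B), $|\sigma|_*\le C$, $\int\sigma=O(N^{-1})$ and $\rho_N\to0$. By continuity of translations, $\tn{\sigma*_zk_0}\to0$ and $\|F^\sigma\|_{L^1L^2}\to0$. Hence $\|r^\sigma\|_\cX\to0$ and $\tn{\wt k-k}\to0$. In particular $k\in\gH_+^2$, and \eqref{eq:Kk} gives $\|e_2\|_{L^1}\to0$. Next, $|u|^2+\|\wt k_\cdot\|^2$ converges in $L^1L^3$, and the first two terms of \eqref{eq:kG} converge in $L^2_tL^6_zL^2_X$. Since $V$ is bounded in $L^{3/2}$ and its support shrinks to a point, their contributions to $\int e_1^2$ tend to zero. So does the last term of $e_1^2$, by \eqref{eq:osc}.
\end{proof}

From now on we fix
$$
m=\|u\|_6+\|u\|_6^2+\|k\|_{6,x}+\|\wt k\|_{6,x}+e_1/\eps+(e_2/\eps)^{1/2},\qquad\|m\|_{L^2(I)}\le C.
$$

\subsection{The Bogoliubov equation}
Let $T(k)=\exp\big(\frac12\iint(k\,a_x^*a_y^*-\text{h.c.})\big)$, and write $T=T(k)$, $\wt T=T(\wt k)$. We recall the standard properties of these operators; see \cite{GMM,BDS}. For kernels in a bounded subset of $\gH^2$ and all $s\in\R$,
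\begin{equation}\label{eq:T}
\|T(k)\zeta\|_{(s)}\le C\|\zeta\|_{(s)},\qquad\|(T(k)-T(k'))\zeta\|_{(s)}\le C\|k-k'\|\|\zeta\|_{(s+1)} .
\end{equation}
Moreover, with $\mathsf c=\cosh k-1$ and $\mathsf s=\sinh k$,
\begin{equation}\label{eq:TaT}
\begin{gathered}
T^*a_xT=a_x+a(\mathsf c_x)+a^*(\mathsf s_x),\\
\|\mathsf c_x\|+\|\mathsf s_x\|\le C\|k_x\|,\qquad|(\mathsf s-k)(x,y)|\le C\|k_x\|\|k_y\| .
\end{gathered}
\end{equation}
Define
$$
\cQ=\int_0^1\tau\,T(\tau k)^*\dG(K\overline k+k\overline K)T(\tau k)\dd\tau,
$$
and define $\wt\cQ$ in the same way from $\wt K$ and $\wt k$. By \eqref{eq:Kk}, \eqref{eq:T} and Lemma \ref{lem:pair},
\begin{equation}\label{eq:Q}
\|\cQ\zeta\|_{(s)}\le Cm^2\|\zeta\|_{(s+1)},\qquad\|(\wt\cQ-\cQ)\zeta\|_{(s)}\le C\eps m^2\|\zeta\|_{(s+2)} .
\end{equation}
For $\zeta=(\zeta_n)_n\in\cF$ put $[\zeta]_{(s)}^2=\sum_n(1+n)^{2s}[\zeta_n]^2$.

\begin{lemma}\label{lem:Bog}
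The equation $i\partial_t\xi=(\dG(h)+\cQ)\xi$, $\xi(0)=\Phi(0)$, defines a unitary evolution with $\xi(t)\in\cF_+(t)$. For $s\ge0$,
$$
\sup_t\|\xi\|_{(s)}\le C\|\Phi(0)\|_{(s)},\qquad\|[\xi]_{(s)}\|_{L^2(I)}\le C\|\Phi(0)\|_{(s+4)} .
$$
In case (A), $\Phi=\exp\big(-\frac i2\int_0^t{\rm Re}\langle K,k\rangle\big)T\xi$. In case (B), $\cU(t):\Phi(0)\mapsto T\xi(t)$ satisfies \eqref{eq:Weyl}.
\end{lemma}

\begin{proof}
We work in the interaction picture of $\dG(h)$. There $\cQ$ is a quadratic Hamiltonian whose coefficients have Hilbert--Schmidt norm at most $Cm^2\in L^1(I)$. The Dyson series on short intervals gives a unitary propagator, as in \cite{GV}, and Gr\"onwall's lemma gives the first bound. Since $\cQ$ commutes with $a(u)$, we have $\xi\in\cF_+$.

Apply \eqref{eq:lin} in the variable $x_1$, the other variables evolving unitarily. This gives
$$
\big\|\|\xi_n\|_{6,x_1}\big\|_{L^2_t}\le C\big(\|\xi_n(0)\|+\|(\cQ\xi)_n\|_{L^1L^2}\big),
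$$
with $C$ independent of $n$. By \eqref{eq:W}, the same expression times $Cn$ bounds $\dG(W)\xi_n$ in $L^1L^2$. Lemma \ref{lem:free} and \eqref{eq:Q} give the second bound.

By \eqref{eq:k} and the formula for the derivative of an exponential,
$$
\wt T^*\big(i\partial_t-\dG(h)\big)\wt T=i\partial_t-\dG(h)+\int_0^1T(\tau\wt k)^*\cP(\wt K)T(\tau\wt k)\dd\tau .
$$
The $\tau$-derivative of the integrand is ${\rm Re}\langle\wt K,\wt k\rangle+T(\tau\wt k)^*\dG(\wt K\overline{\wt k}+\wt k\overline{\wt K})T(\tau\wt k)$. Integrating by parts in $\tau$, we get
\begin{equation}\label{eq:frame}
\wt T^*\big(i\partial_t-\dG(h)-\cP(\wt K)\big)\wt T=i\partial_t-\dG(h)-\wt\cQ-\tfrac12{\rm Re}\langle\wt K,\wt k\rangle .
\end{equation}
In case (A) the same identity holds without tildes, which gives the formula for $\Phi$.

In case (B), \eqref{eq:frame} shows that the unitary built from $\wt T$ and $\wt\cQ$ satisfies \eqref{eq:Weyl} with $\wt K$ in place of $K$. As $N\to\infty$ it converges strongly to $\cU(t)$, by \eqref{eq:T} and \eqref{eq:Q}. The solutions $\varphi$ converge by \eqref{eq:lin}, because $(\wt K-K)\overline\varphi\to0$ in $L^1L^2$ for $\varphi\in\cX$. So \eqref{eq:Weyl} passes to the limit.
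\end{proof}

\section{A Strichartz estimate for interacting particles}\label{sec:nbody}

Let $\cV=\sum_{i<j}V(x_{ij})$ on $L^2(\R^{3n})$. This is not a small perturbation if $\beta=1$, or if $n$ is large. We use the positive commutator of Lavine \cite{Lav}, known in dispersive equations as the interaction Morawetz estimate \cite{CKSTT}. Since we control no derivative, the multiplier has to be truncated in momentum.

\begin{lemma}\label{lem:nbody}
There is a universal $p_0$ with the following property. If $i\partial_t\psi=(-\Delta+\cV)\psi+F$ on $[t_0,t_1]$, with $F\in L^1L^2$, then
$$
\|\psi\|_\cX\le C(1+n)^{p_0}\big(\|\psi(t_0)\|+\|F\|_{\cX'}\big),
$$
where $C$ depends only on $w$.
\end{lemma}

\begin{proof}
Let $n\ge2$. By scaling we may assume that $V=\gamma w$, where $\gamma\le2$. We write $\preceq$ for an inequality up to a factor $Cn^{C'}$ with $C'$ universal.

Let $\psi^0$ be the free solution with the same datum and source, and let $\varphi=\psi-\psi^0$. With $\alpha$ running over the pairs, put
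$$
b_0=\|\psi^0\|_\cX,\qquad b=\max_\alpha\|\one_{|x_\alpha|\le R}\,\varphi\|_{L^2_{t,x}},\qquad B=b+b_0 .
$$
We have $i\partial_t\varphi=(-\Delta+\cV)\varphi+\cV\psi^0$ and $\varphi(t_0)=0$. Lemma \ref{lem:free} and the $L^2$ identity give
\begin{equation}\label{eq:phi}
\|\varphi\|_\cX\preceq B,\qquad\sup_t\|\varphi\|^2\preceq Bb_0 .
\end{equation}
It remains to prove $b\preceq b_0$.

Let $p_{ij}=-\frac i2(\nabla_i-\nabla_j)$ and $\tau_y^\alpha=e^{iy\cdot p_\alpha}$. Thus $\tau^{ij}_y$ shifts $x_i$ by $y/2$ and $x_j$ by $-y/2$. Fix $L\ge1$ and put $\rho=(R+3)L^{1/8}$.

\medskip\noindent{\bf Step 1.}
We claim that for $|y|\le2/L$,
\begin{equation}\label{eq:high}
\|A\varphi\|_{L^2_{t,x}}\preceq L^{-1/8}B,\qquad A:=\one_{|x_\alpha|\le\rho}(\tau_y^\alpha-1).
\end{equation}
The local smoothing estimate $\int\|\one_{|x_\alpha|\le\rho}|p_\alpha|^{1/2}e^{it\Delta}\eta\|^2\dd t\le C\rho\|\eta\|^2$ of \cite{KPV} gives
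$$
\int\|Ae^{it\Delta}\eta\|^2\dd t\le C\rho L^{-1}\|\eta\|^2 .
$$
Now $\varphi$ is a sum of free Duhamel integrals of the functions $V(x_{\alpha'})\psi$, each of $L^2_{t,x}$ norm at most $CB$. If $\alpha$ and $\alpha'$ are disjoint, \eqref{eq:orth} bounds the contribution by $C(\rho/L)^{1/2}B$. Otherwise split the integral at $t-s=t_2:=\rho L^{1/2}$. The part $t-s\le t_2$ contributes $C(t_2\rho/L)^{1/2}B$, by the Cauchy--Schwarz inequality in $s$. The rest contributes $C\rho^{3/2}t_2^{-1/2}B$, by \eqref{eq:disp}. This proves \eqref{eq:high}.

\medskip\noindent{\bf Step 2.}
Let $\chi$ be the dilate of a fixed smooth radial non-increasing probability density, supported in $|y|\le1/L$. Put $\chi_2=\chi*\chi$, $\chi^\alpha=\int\chi(y)\tau_y^\alpha\dd y$ and $\mathbf e(x)=\nabla\langle x\rangle$. Define
$$
M=\sum_\alpha M_\alpha,\qquad M_\alpha=\chi^\alpha\big(p_\alpha\cdot\mathbf e(x_\alpha)+\mathbf e(x_\alpha)\cdot p_\alpha\big)\chi^\alpha .
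$$
Moving $\mathbf e$ to the left, we obtain
$$
M_\alpha=2i\int\mathbf e(x_\alpha)\cdot\nabla\chi_2(y)\,\tau_y^\alpha\dd y+M_\alpha' .
$$
Here $M'_\alpha$ is a superposition of the $\tau_y^\alpha$, $|y|\le2/L$, with coefficient functions whose supremum norms have integral $O(1)$. In particular $M$ has norm $\preceq L$ on $L^2$ and on $\cX$.

The commutator $[\Delta,M]$ is bounded. Since $\langle x\rangle$ is convex and $-\Delta^2\langle x\rangle=15\langle x\rangle^{-7}$,
\begin{equation}\label{eq:kin}
i[-\Delta,M_\alpha]\ge30\,\chi^\alpha\langle x_\alpha\rangle^{-7}\chi^\alpha .
\end{equation}

We turn to the commutator with $V_{12}=V(x_{12})$. Write $\simeq$ for equality up to terms whose time integral is $\preceq L^{-1/8}B^2$. Since $V$ is Lipschitz with compact support, the terms $[V_{12},M'_\alpha]$ are of this kind. Let
$$
\mathbf v_y(x)=2\nabla\chi_2(y)\big(V(x+y/2)-V(x)\big).
$$
It is supported in $|x|\le R+1$, and $\int\|\mathbf v_y\|_\infty\dd y\le C$. For $j\ge3$, using $\tau_y^{1j}=\tau_y^{12}\tau_y^{2j}$,
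\begin{align*}
\langle\varphi,i[V_{12},M_{1j}]\varphi\rangle&\simeq\int\big\langle\varphi,\mathbf e(x_{1j})\cdot\mathbf v_y(x_{12})\,\tau_y^{1j}\varphi\big\rangle\dd y,\\
\langle\varphi,i[V_{12},M_{2j}]\varphi\rangle&\simeq-\int\big\langle\tau^{12}_{y/2}\varphi,\mathbf e(x_{2j}-\tfrac y4)\cdot\mathbf v_y(x_{12})\,\tau_y^{1j}\tau^{12}_{-y/2}\varphi\big\rangle\dd y .
\end{align*}
In the second line we may drop the shift $y/4$, and by \eqref{eq:high} also both factors $\tau^{12}_{\pm y/2}$. The sum of the two lines then contains $\mathbf e(x_{1j})-\mathbf e(x_{2j})$, which is $O(\langle x_{1j}\rangle^{-1})$ on the support of $\mathbf v_y(x_{12})$. So we may replace $\tau_y^{1j}$ by $1$, using \eqref{eq:high} for $|x_{1j}|\le\rho$ and the factor $\rho^{-1}$ elsewhere.

We have $\int\mathbf v_y\dd y=-\nabla V_L$, where $V_L=\int\chi_2(y)V(\cdot+y/2)\dd y$ is radial and non-increasing. By convexity of $\langle x\rangle$,
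$$
\langle\varphi,i[V_{12},M_{1j}+M_{2j}]\varphi\rangle\simeq-\big\langle\varphi,(\mathbf e(x_{1j})-\mathbf e(x_{2j}))\cdot\nabla V_L(x_{12})\varphi\big\rangle\ge0 .
$$
In the same way,
$$
\langle\varphi,i[V_{12},M_{12}]\varphi\rangle\simeq-2\big\langle\varphi,(\mathbf e\cdot\nabla(\chi_2*V))(x_{12})\varphi\big\rangle\ge0 .
$$
The remaining $M_\alpha$ commute with $V_{12}$.

Now integrate $\partial_t\langle\varphi,M\varphi\rangle$. By \eqref{eq:phi}, the boundary term and the term with the source $\cV\psi^0$ are $\preceq LBb_0$. By \eqref{eq:high}, the factors $\chi^\alpha$ in \eqref{eq:kin} can be removed on $|x_\alpha|\le R$. We obtain
$$
b^2\preceq LBb_0+L^{-1/8}B^2 .
$$
Choosing $L$ to be a large constant times a large power of $n$ gives $b\preceq b_0$.
\end{proof}

\section{Bogoliubov approximation}\label{sec:Bog}

We may assume $\eps\le1$, since $D_N\le2$. Let $U_N(t)$ be the unitary map of \cite{LNSS}, which sends $\sum_nu(t)^{\otimes(N-n)}\otimes_s\psi_n$ to $(\psi_n)_{n\le N}\in\cF_+(t)$. As in \cite{BDS,BNNS}, we remove the correlations by a Bogoliubov transformation.

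Put $L_{xy}=u(x)a_y+u(y)a_x$. Define maps with values in $L^2(\R^6;\cF)$ by
$$
\sA\zeta=V(x-y)^{1/2}a_xa_y\zeta,\qquad\sL\zeta=w_N(x-y)^{1/2}\,\wt T^*L_{xy}\wt T\zeta .
$$
We write $\|\cdot\|_{(s)}$ also for the norm of $L^2(\R^6;\cF_s)$, and we put $\{\zeta\}_{(s)}=\|u\|_6\|a_x\wt T\zeta\|_{L^3_x\cF_s}$. By H\"older's inequality, for every finite measure $\sigma\ge0$,
\begin{equation}\label{eq:AL}
\|\sA\zeta\|_{(s)}\le C\gamma^{1/2}[\zeta]_{(s+1)},\qquad
\iint\sigma(x-y)\|L_{xy}\wt T\zeta\|_{(s)}^2\le C\{\zeta\}_{(s)}^2\int\sigma .
\end{equation}
In particular $\|\sL\zeta\|_{(s)}\le C\{\zeta\}_{(s)}$. Use \eqref{eq:TaT} and interpolate $L^3$ between $L^2$ and $L^6$ in each sector. This gives, for all $r,s\in\R$,
\begin{equation}\label{eq:interp}
\{\zeta\}_{(s)}\le C\big(m\|\zeta\|_{(r)}[\zeta]_{(2s+1-r)}\big)^{1/2}+Cm\|\zeta\|_{(s+1/2)} .
\end{equation}
Only the one-body norms $\|\zeta_n\|_{6,x_1}$ are needed on the right side.

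\begin{lemma}\label{lem:gen}
Let $\nu=\langle|u|^2,g*|u|^2\rangle$ and
$$
E_N=\frac{N-1}2\iint\big(w_N(1-\omega^2)\big)(x-y)|u(x)u(y)|^2-(N-\tfrac12)\nu+\tfrac12{\rm Re}\langle\wt K,\wt k\rangle .
$$
Then $\xi_N=e^{i\int_0^tE_N}\wt T^*U_N\Psi_N$ solves $i\partial_t\xi_N=(\dG(h)+\cQ+\cE)\xi_N$. Here $\cE$ is the symmetric operator on $\cF_+(t)$ given by
\begin{equation}\label{eq:E}
\begin{aligned}
\langle\eta,\cE\zeta\rangle={}&\tfrac12\big\langle(\sA+\sL+\sY)\eta,(\sA+\sL+\sY)\zeta\big\rangle\\
&-\tfrac12\iint g(x-y)\langle L_{xy}\wt T\eta,L_{xy}\wt T\zeta\rangle+\langle\eta,\cE_0\zeta\rangle .
\end{aligned}
\end{equation}
For all $s\in\R$ the remainders satisfy $\|\sY\zeta\|_{(s)}\le C\eps m\|\zeta\|_{(s+2)}$ and
$$
|\langle\eta,\cE_0\zeta\rangle|\le C\eps m\Big(\|\eta\|_{(-s)}\{\zeta\}_{(s)}+\{\eta\}_{(-s)}\|\zeta\|_{(s)}+m\|\eta\|_{(-s)}\|\zeta\|_{(s+2)}\Big).
$$
\end{lemma}

\begin{proof}
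The propagator of $h$ maps $u(0)$ to $u(t)$, so its second quantization intertwines $U_N(0)$ and $U_N(t)$. Hence $U_N\Psi_N$ has the generator $\dG(h)+U_N(\cV-\dG(W))U_N^*$.

Let $\gn=\sqrt{(N-\cN)_+}$ and $\gd=\gn\sqrt{(N-\cN-1)_+}-(N-1)$. Then
\begin{equation}\label{eq:sqrt}
|\gn-\sqrt{N-1}|\le\frac{C(1+\cN)}{\sqrt N},\quad|\gd|\le C(1+\cN),\quad|\gd+\cN-\tfrac12|\le\frac{C(1+\cN)^2}N .
\end{equation}
We have $U_{N-1}a_xU_N^*=a_x+u(x)\gn$. Since $N-1=(N-1)f+G$, it follows that
\begin{align*}
U_{N-2}a_xa_yU_N^*&=Z_{xy}+(N-1)f(x-y)u(x)u(y),\\
Z_{xy}&=a_xa_y+L_{xy}\gn+\big(G(x-y)+\gd\big)u(x)u(y).
\end{align*}
Put $F=F^g$, $\wt F=F^{\wt g}$ and $\wt\nu=\langle u,\wt F\rangle$. Expanding $\cV=\frac12\iint Va_x^*a_y^*a_xa_y$, we get the following identities of forms on $\cF_+$:
\begin{align*}
U_N\cV U_N^*&=\frac12\iint VZ_{xy}^*Z_{xy}+\cP(\wt K)+\big(a(\wt F)\gn+\text{h.c.}\big)+\wt\nu\gd\\
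&\quad+\frac{N-1}2\iint w_N(f^2+2f\omega)|u\otimes u|^2,\\
U_N\dG(W)U_N^*&=\frac12\iint gL_{xy}^*L_{xy}+\big(\gn\,a(F)+\text{h.c.}\big)+\nu(N-\cN).
\end{align*}
The right sides make sense on all of $\cF_+$ and leave the subspace $\cN\le N$ invariant.

Subtract them, note that $f^2+2f\omega=1-\omega^2$, and apply \eqref{eq:frame}. This gives \eqref{eq:E}, with $\sY=V^{1/2}\wt T^*Z_{xy}\wt T-\sA-\sL$ and
$$
\cE_0=\wt\cQ-\cQ+\wt T^*\Big[\big(\gn\,a(\wt F-F)+[a(\wt F),\gn]+\text{h.c.}\big)+\wt\nu\gd+\nu(\cN-\tfrac12)\Big]\wt T .
$$
The operator $\sY$ is $V^{1/2}$ times
$$
\big(\wt T^*a_xa_y\wt T-a_xa_y-\wt k\big)+\big(\wt k+G\,u\otimes u\big)+\wt T^*\big(L_{xy}(\gn-\sqrt{N-1})+u(x)u(y)\gd\big)\wt T .
$$
By \eqref{eq:TaT} and normal ordering, the first bracket applied to $\zeta$ has $\cF_s$ norm at most
$$
C\big(\|\wt k_x\|\|a_y\zeta\|_{(s+1/2)}+\|\wt k_y\|\|a_x\zeta\|_{(s+1/2)}+\|\wt k_x\|\|\wt k_y\|\|\zeta\|_{(s+1)}\big).
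$$
Together with \eqref{eq:sqrt}, this gives $\|\sY\zeta\|_{(s)}\le Ce_1\|\zeta\|_{(s+2)}$.

In $\cE_0$, H\"older's inequality gives
$$
\|\gn\,a(\wt F-F)\wt T\zeta\|_{(s)}\le\sqrt N\|(\wt g-g)*|u|^2\|_2\{\zeta\}_{(s)}\le e_1\{\zeta\}_{(s)}.
$$
The other terms are bounded by \eqref{eq:Q} and \eqref{eq:sqrt}, using $\|\wt F\|+\wt\nu\le Cm^2$ and $|\wt\nu-\nu|\le Cme_1$.
\end{proof}

The subspace $\cF_+(t)$ is not invariant under the flow of $-\Delta+\cV$, so we need to test with general vectors. For $\eta\in\gH^n$ let $\eta_+=Q^{\otimes n}\eta$. For a function $A$ of $x_1$ or of $x_{12}$ we have $\|A(1-Q_1)\eta\|\le\|A\|_3\|u\|_6\|\eta\|$, and the projections on the variables not involved commute with $A$. Hence, for $\Xi\in L^2(\R^6;\cF_+)$ and $s\ge0$,
\begin{equation}\label{eq:proj}
\begin{gathered}
\|\eta_+\|_{6,z}\le\|\eta\|_{6,z}+2m\|\eta\|,\\
|\langle\sA(\eta_+-\eta),\Xi\rangle|\le C(1+n)^{s+1}m\|\eta\|\|\Xi\|_{(-s)} .
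\end{gathered}
\end{equation}

The next lemma takes the place of the kinetic estimate of \cite{NN2}. Only the norm of the solution appears on its right side. The point is that each sector may use its own partition of time.

\begin{lemma}\label{lem:apriori}
Let $p=3p_0+15$, and let $J\subset I$ be a compact interval. Suppose that $\zeta(t)\in\cF_+(t)$ solves
$$
i\partial_t\zeta=(\dG(h)+\cQ+\cE)\zeta+\mathsf F\quad\text{on }J.
$$
Assume that $\zeta\in C(J;\cF_s)$, $[\zeta]_{(s)}\in L^2(J)$ and $\mathsf F\in L^1(J;\cF_s)$ for all $s$. Then
$$
\|[\zeta]_{(-p)}\|_{L^2(J)}\le C\Big(\sup_J\|\zeta\|+\sup_n\|\mathsf F_n\|_{\cX'(J)}\Big).
$$
\end{lemma}

\begin{proof}
Call the left side $Y$, and the two terms in the bracket $E$ and $\Sigma$. Write $\bar n=1+n$. We have $i\partial_t\zeta_n=(-\Delta+\cV)\zeta_n+R_n+\mathsf F_n$, where for $\eta\in\gH^n$,
$$
\langle\eta,R_n\rangle=\langle\eta,(\dG(W)+\cQ)\zeta\rangle+\langle\eta_+,\cE\zeta\rangle-\tfrac12\langle\sA\eta,\sA\zeta\rangle .
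$$
Put $\mathsf n(\eta)=[\eta]+m\|\eta\|$ and $\vartheta=(mE[\zeta]_{(-p)})^{1/2}+mE$.

By \eqref{eq:E}, the terms that contain $\sA\zeta$ add up to $\frac12\langle\sA(\eta_+-\eta)+(\sL+\sY)\eta_+,\sA\zeta\rangle$. By \eqref{eq:AL}, \eqref{eq:interp} and \eqref{eq:proj}, this is at most
$$
C\bar n^{p+3}\big(m\|\eta\|\,\mathsf n(\eta)\big)^{1/2}[\zeta]_{(-p)} .
$$
In the other terms we put $\zeta$ in the weight $s=-(p+1)/2$. Then \eqref{eq:interp} with $r=0$ gives $\{\zeta\}_{(s)}\le C\vartheta$. Letting $\dG(W)$ and $\cQ$ act on $\eta$, we bound these terms by $C\bar n^{p/2+3}\mathsf n(\eta)\vartheta$. Symmetrization does not increase the norm of $\cX$. So on every subinterval $J'$,
$$
\|R_n\|_{\cX'(J')}\le C\bar n^{p+3}\|m\|_{L^2(J')}^{1/2}\|[\zeta]_{(-p)}\|_{L^2(J')}+C\bar n^{p/2+3}\|\vartheta\|_{L^2(J')} .
$$

Divide $J$ into $j_n$ intervals with $\|m\|^2_{L^2(J')}\le C/j_n$. On each one apply Lemma \ref{lem:nbody}, using $\|\zeta_n\|\le E$ at its left endpoint, and add the squares. With $p_1=p_0+3$ we get
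$$
\bar n^{-p}\|[\zeta_n]\|_{L^2(J)}\le C_1\bar n^{p_1}\Big(\bar n^{-p}j_n^{1/2}(E+\Sigma)+j_n^{-1/4}Y+\bar n^{-p/2}\big(\sqrt{EY}+E\big)\Big).
$$
Choose $j_n=\lceil(4C_1\bar n^{p_1+2})^4\rceil$. Since $p=3p_1+6$, each term is $O(\bar n^{-2})$. Summing over $n$ gives
$$
Y\le\tfrac12Y+C\big(E+\Sigma+\sqrt{EY}\big).
$$
As $Y$ is finite, the claim follows.
\end{proof}

The qualitative assumptions of Lemma \ref{lem:apriori} hold for $\xi_N$. Indeed, for fixed $N$ the potential is bounded. So on compact intervals $\Psi_N\in\cX$ and $(\cV-\dG(W))\Psi_N\in L^1L^2$. By \eqref{eq:T} and \eqref{eq:frame}, $(i\partial_t-\dG(h))\xi_N\in L^1(J;\cF_s)$ for all $s$. The argument of Lemma \ref{lem:Bog} then gives $[\xi_N]_{(s)}\in L^2(J)$.

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:det}\,(A)]
Let $p_*=p+8$, and put $\Lambda_0=\|\Phi(0)\|_{(p_*)}$. The phase below does not depend on $\Phi(0)$, so by density we may assume that $\Phi(0)$ has finitely many particles.

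The term $\frac12\langle\sL\eta,\sL\xi\rangle$ in \eqref{eq:E} combines with the $g$-term into an expression with the potential $w_N-g$, whose mass is at most $C\eps$. Every other term contains $\sA$, $\sY$ or $\cE_0$, and $\gamma^{1/2}\le C\eps$. Using the weights $\pm(p+2)$, we obtain for $\eta\in\cF_+(t)$,
\begin{equation}\label{eq:cons}
|\langle\eta,\cE\xi\rangle|\le C\eps\big([\eta]_{(-p)}+m\|\eta\|\big)\big([\xi]_{(p+4)}+m\|\xi\|_{(p+4)}\big).
\end{equation}
By Lemma \ref{lem:Bog}, the last factor has $L^2(I)$ norm at most $C\Lambda_0$. With \eqref{eq:proj} this gives $\|(\cE\xi)_n\|_{\cX'}\le C\eps\Lambda_0$ for all $n$.

Apply Lemma \ref{lem:apriori} to $\zeta=\xi_N-\xi$ and $\mathsf F=\cE\xi$ on $J=[0,t_1]$. With $E=\sup_J\|\zeta\|$, it gives
$$
\|[\zeta]_{(-p)}\|_{L^2(J)}\le C(E+\eps\Lambda_0).
$$
We have $\partial_t\|\zeta\|^2=2\,{\rm Im}\langle\zeta,\cE\xi\rangle$ and $\|\zeta(0)\|\le\Lambda_0/N$. So \eqref{eq:cons} yields
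$$
E^2\le N^{-2}\Lambda_0^2+C\eps\Lambda_0(E+\eps\Lambda_0).
$$
Hence $E\le C\eps\Lambda_0$, uniformly in $t_1$. By \eqref{eq:T}, also $\|(\wt T-T)\xi\|\le C\eps\Lambda_0$. Lemma \ref{lem:Bog} now gives
$$
\|U_N\Psi_N-e^{i\theta}\Phi\|\le C\eps\Lambda_0,\qquad\theta(t)=-\int_0^t\big(E_N-\tfrac12{\rm Re}\langle K,k\rangle\big).
$$
This is the asserted bound.

For $c=1$ we have
$$
\theta'-\frac N2\nu=\frac{N-1}2\iint w_N\omega^2|u\otimes u|^2-\frac12{\rm Re}\big(\langle\wt K,\wt k\rangle-\langle K,k\rangle\big).
$$
The first term has $L^1(I)$ norm at most $CN\gamma^2$. For bounded $\sigma$ we have $\|K^\sigma\|_{\cX'}\le C\ell^{-1/2}|\sigma|_*$, because $u\in L^4_{t,x}$. The same bound holds for $\|k^\sigma\|_\cX$, by \eqref{eq:lin}. Since $|\wt g-g|_*\le C\gamma$, the second term has $L^1(I)$ norm at most $C\gamma/\ell$. Both bounds are $O(N^{2\beta-1})$, and this is $O(\eps)$ because $N^{\beta-1/2}\le C\eps\le C$.
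\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}\,(B)]
Again we may assume that $\Phi(0)$ has finitely many particles. Now $u$, $k$ and $\xi$ are independent of $N$. Fix $s=p+2$. By Lemma \ref{lem:apriori}, the functions $\|\sA\xi_N\|_{(-s)}$ and $\{\xi_N\}_{(-s)}$ are bounded in $L^2(I)$. Also, $a_x\wt T\xi_N$ is bounded in $L^4_tL^3_x\cF_{-s}$, by \eqref{eq:TaT} and interpolation.

\medskip\noindent{\bf Step 1: a contact relation.}
We claim that for every $\Theta\in L^2(I\times\R^3;\cF_s)$,
\begin{equation}\label{eq:contact}
\cJ_N(\Theta):=\int_I\Big\langle w_N^{1/2}(x-y)\,\Theta\big(t,\tfrac{x+y}2\big),\big(\sA+\omega(x-y)\sL\big)\xi_N\Big\rangle\dd t\to0 .
\end{equation}
The functionals $\cJ_N$ are uniformly bounded. So we may take $\Theta=\vartheta(t,X)\eta$, where $\vartheta$ and $\eta\in\gH^n$ are smooth with compact support, and $\vartheta$ vanishes near the ends of $I$.

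Choose an even $\chi\in C_c^\infty(\R^3)$ that equals $1$ on $|z|\le R$. Put
$$
\Xi=\frac12\iint j(t,x,y)a_x^*a_y^*\eta\dd x\dd y,\qquad j=\sqrt{N-1}\,(\omega\chi)(x-y)\,\vartheta\big(t,\tfrac{x+y}2\big).
$$
We have $\omega(z)\le C/(N|z|)$ and $2\Delta\omega=-Vf$, and $\nabla\omega=O(N^{-1})$ on the support of $\nabla\chi$. Hence, uniformly in $t$,
\begin{gather*}
\|\Xi\|+\|\Xi\|_{6,x_1}=O(N^{-1/2}),\qquad\sA\Xi=w_N^{1/2}\omega\,\Theta+O(N^{-1}),\\
\big(i\partial_t+\dG(\Delta)\big)\Xi=-\frac{\sqrt{N-1}}2\iint Vf\,a_x^*a_y^*\Theta\dd x\dd y+O(N^{-1/2}).
\end{gather*}
For the formula for $\sA\Xi$, note that $a_xa_y\Xi-j\eta$ has compact support in $(x,y)$ and norm $O(N^{-1/2})$, while $\int V=O(N^{-1})$.

Test the equation for $\xi_N$ with $\Xi$:
$$
\int\big\langle(i\partial_t+\dG(\Delta))\Xi,\xi_N\big\rangle\dd t=\int\Big(\langle\Xi,(\dG(W)+\cQ)\xi_N\rangle+\langle\Xi_+,\cE\xi_N\rangle\Big)\dd t .
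$$
The left side is $-\frac12\int\langle w_N^{1/2}f\Theta,\sA\xi_N\rangle\dd t+o(1)$. On the right, every term without $\sA\Xi_+$ involves only the $L^2$ and one-body norms of $\Xi$, and so tends to zero. In the remaining term we may replace $\Xi_+$ by $\Xi$, by \eqref{eq:proj}, because $(\sA+\sL+\sY)\xi_N$ takes values in $\cF_+$. We may also drop $\sY\xi_N$. So the right side is $\frac12\int\langle w_N^{1/2}\omega\Theta,(\sA+\sL)\xi_N\rangle\dd t+o(1)$. Since $f+\omega=1$, this proves \eqref{eq:contact}.

\medskip\noindent{\bf Step 2: conclusion.}
We have $i\partial_t\langle\xi,\xi_N\rangle=\langle\xi,\cE\xi_N\rangle$. In \eqref{eq:E}, the terms with $\sY$ or $\cE_0$ tend to zero in $L^1(I)$. So do the terms with $\sA\xi$. Indeed, $\xi$ is fixed, $[\xi]_{(s+1)}\in L^2(I)$, and $V$ is bounded in $L^{3/2}$ with shrinking support.

Put $\Theta(t,X)=2u(t,X)T^*a_XT\xi(t)$. By Lemma \ref{lem:pair} and the power series for $\cosh$ and $\sinh$,
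$$
\wt T^*a_x\wt T\xi\to T^*a_xT\xi\quad\text{in }L^4_tL^3_x\cF_s .
$$
Write $\wt L_z=\wt T^*L_{X+z/2,X-z/2}\wt T$. Since $u\in L^4L^6$, continuity of translations gives $\wt L_z\xi\to\Theta$ in $L^2_{t,X}\cF_s$, uniformly for $|z|\le R/N$. Moreover,
$$
\int\langle\Theta,\wt L_z\xi_N\rangle\dd X=\sum_\pm\int\big\langle\overline{u(x\pm z)}\,\Theta(x\pm z/2),\wt T^*a_x\wt T\xi_N\big\rangle\dd x .
$$
The left entries on the right side are continuous in $z$, with values in $L^{4/3}_tL^{3/2}_x\cF_s$. So for $|z|\le R/N$ this expression differs from its value at $z=0$ by $o(1)$ in $L^1(I)$.

As $\int\wt g\to\int g$, we may therefore replace $g$ by $w_Nf$ in the second line of \eqref{eq:E}. Up to $o(1)$ in $L^1(I)$,
$$
2\langle\xi,\cE\xi_N\rangle=\big\langle w_N^{1/2}\Theta,(\sA+\sL-f\sL)\xi_N\big\rangle .
$$
Thus $\langle\xi(t),\xi_N(t)\rangle=1-\frac i2\cJ_N(\one_{[0,t]}\Theta)+o(1)$, uniformly in $t$. The functions $\one_{[0,t]}\Theta$, $t\in I$, form a relatively compact set, so \eqref{eq:contact} holds uniformly on them. It follows that $\sup_t\|\xi_N-\xi\|\to0$. Since also $\sup_t\|(\wt T-T)\xi\|\to0$, the proof is complete.
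\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Statements (i)--(iii) follow from Lemma \ref{lem:Hartree}(a) and Theorem \ref{thm:det}. We prove (iv).

Let $u$ and $\Psi$ be the condensate and the right side of \eqref{eq:ansatz} for $g=w_N$. Let $u'$ and $\Psi'$ be the same objects for the potential in (ii) or (iii). Since $\beta>0$, the distance from $\Psi_N$ to $\Psi'$, up to a phase, is $o(\min\{1,N^{\beta-1/2}\})$. It is therefore enough to separate $\Psi$ from $\Psi'$.

\medskip\noindent{\bf Step 1.}
We show that $\sup_t\|Qu'\|\ge C^{-1}\gamma$ for large $N$. Suppose that this supremum is $o(\gamma)$ along a subsequence. Let $v$ solve \eqref{eq:Hartree} with $g=b\delta$, where $b=\int w$. By \eqref{eq:Lip}, $u\to v$ in $\cX$.

If $\beta=1$, it follows that $u'=e^{i\theta(t)}v$. Since $8\pi\ga<b$, comparing the two equations shows that $|v|^2v$ is a multiple of $v$ for almost every $t$.

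If $\beta<1$, then $u'\to v$ as well, and $(u-u')/(1-c_N)$ is bounded in $\cX$ by \eqref{eq:Lip}. Any weak limit $\dot v$ of this quotient solves
$$
(i\partial_t+\Delta)\dot v=b\big(|v|^2v+2|v|^2\dot v+v^2\overline{\dot v}\big).
$$
Our assumption and the normalization of $u$ and $u'$ give $\dot v=i\theta(t)v$ with $\theta$ real. The function $\theta$ is absolutely continuous, because $v$ and $\dot v$ solve equations with sources in $L^1L^2$. Substituting, we find $-\theta'v=b|v|^2v$.

In both cases, for almost every $t$, the function $|v(t)|^2$ is a multiple of $\one_S$ for a set $S$ of finite positive measure. Subadditivity in $y$ gives $|S\triangle(S+y)|\ge c_S|y|$ for small $y$. Then $\int\varpi(y)^2|y|^{-4}\dd y=\infty$ for $v$. This contradicts Lemma \ref{lem:Hartree}.

\medskip\noindent{\bf Step 2.}
Choose $t$ with $d:=\|Qu'\|\ge C^{-1}\gamma$. Let $O=d^{-1}(|u'\rangle\langle u'|-|u\rangle\langle u|)$, an operator of norm one. Then
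$$
U_N\big(\dG(O)+Nd\big)U_N^*=d\,\cN+\dG(QOQ)+\big(\gn\,a(QOu)+\text{h.c.}\big).
$$
The vector $\Phi(t)$ has only even components, and its moments of $\cN$ are bounded by Lemma \ref{lem:Bog}. Hence
$$
\|(\dG(O)+Nd)\Psi\|\le C\sqrt N,\qquad|\langle\Psi,(\dG(O)+Nd)\Psi\rangle|\le C .
$$
The same bounds hold for $\Psi'$, with $-Nd$ in place of $Nd$. For any choice of the phase of $\Psi'$ we get
\begin{align*}
2Nd\,|\langle\Psi,\Psi'\rangle|&=\big|\langle(\dG(O)+Nd)\Psi,\Psi'\rangle-\langle\Psi,(\dG(O)-Nd)\Psi'\rangle\big|\\
&\le C+C\sqrt N\|\Psi-\Psi'\| .
\end{align*}
Here $\|\Psi\|\to1$ and $Nd\ge C^{-1}N^\beta\to\infty$. It follows that
$$
\|\Psi-\Psi'\|\ge C^{-1}\min\{1,\sqrt N\,d\}\ge C^{-1}\min\{1,N^{\beta-1/2}\}
$$
for large $N$, which proves (iv).
\end{proof}

\end{document}
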